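\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\O{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\G{\mathbf{G}}
\def\I{\mathbf{I}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\Gal{\mathrm{Gal}}
\def\Aut{\mathrm{Aut}}
\def\Lie{\mathrm{Lie}\,}
\def\an{\mathrm{an}}
\def\inv{\mathrm{inv}}
\def\ovl#1{\overline{#1}}
\def\dg#1{\langle #1\rangle}
\def\pf{{\indent\textit{Proof.}\ }}
\def\qed{\hfill$\square$}
\def\sect#1{\vspace{3ex}\indent{\bf #1}\par\vspace{1ex}}
\def\para#1#2{\vspace{1ex}\indent{\bf #1.}\ {\it #2.}\ }
\def\stat#1{\vspace{1ex}\indent{\bf #1.}\ }

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\sf Degrees of subvarieties of $p$-adically uniformized\\ Shimura varieties}

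\vspace{4ex}
\begin{minipage}{11cm}
\begin{small}
We prove that, on the cover of prime power level $N=\ell^k$ of a Shimura
variety uniformized by Drinfeld's symmetric space, the degree of every
curve is divisible by the order of $\SL_2(\Z/N)$, up to a factor
independent of $N$. For subvarieties of dimension $m$ and split $\ell$,
the corresponding moduli are $\ell^{m+1}-1$ and $N^{2m+1}$. Hence the
integral Hodge conjecture fails for these compact ball quotients below
the middle dimension. The defect grows at least like $N^3$, and it
involves primes which do not divide the level.
\end{small}
\end{minipage}
\end{center}

\sect{1. Introduction}

In \cite{Mu}, Mumford obtained a fake projective plane as a quotient of
Drinfeld's symmetric space over $\Q_2$, and two more come from the
groups of Cartwright, Mantero, Steger and Zappa \cite{CMSZ}. Kato
\cite{Ka}, and Kato and Ochiai \cite{KO}, recognized these surfaces as
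components of Shimura varieties. They described the groups by congruence
conditions and then applied the uniformization theorem of Rapoport and
Zink \cite{RZ} (see also \cite{Va}). The same Shimura data exist in every
dimension $d$. They give towers of compact ball quotients which have the
Betti numbers of $\mathbb{P}^d$ outside the middle degree. For $d=4$ some
of them are commensurable with fake projective fourfolds of Prasad and
Yeung \cite{PY}.

One would like to know how far the likeness to projective space goes,
and what trace the congruence conditions leave in the geometry. Projective
space has linear subspaces. The members of the tower have, as we shall
see, integral Hodge classes of bounded degree in each dimension $m<d/2$.
Are these classes algebraic, and if not, which degrees can a subvariety
have? For $d\geq2$ the varieties are rigid, and when $d+1$ is prime they
have no proper Shimura subvarieties of positive dimension. So neither
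variation in moduli nor special cycles are of help.

We show that the degrees obey an arithmetic law. Let $X$ be one of these
varieties, uniformized at $p$. Let $X(N)$ be its cover of level
$N=\ell^k$ with $\ell\neq p$, and measure degrees by the Hodge line
bundle. Our main theorem (Theorem 3.4) says that there is an integer
$c\geq1$, independent of $\ell$ and $k$, such that
$$
c\cdot\deg Z\equiv0\pmod{|\SL_2(\Z/N)|}\qquad
\text{for every curve }Z\subset X(N).
$$
Thus each curve has the divisibility which it would have if it were a
Shimura curve of level $N$. For subvarieties of dimension $m$, and $\ell$
split in the reflex field, we also obtain the moduli $\ell^{m+1}-1$ and
$N^{2m+1}$, the latter up to a factor depending on $\ell$. It follows
that for $d\geq3$ and large $N$ the integral Hodge conjecture fails on
$X(N)$, for non-torsion classes (Corollary 3.6). Because of the factor
$\ell^2-1$ in $|\SL_2(\Z/N)|$, it fails already at Iwahori level. The
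general theorem behind this (Theorem 2.3) is optimal for curves, in
ambient varieties of every dimension (Remark 3.7).

The proof plays the prime $p$ against the prime $\ell$. The level
structure carries classes of degree $2m+1$, of Chern--Simons type, and
integrating them over an $m$-dimensional cycle gives a class in Galois
cohomology. The uniformization at all the conjugate places above $p$
forces this class to vanish if the cycle comes from $X(N)$. Its local
invariant at $\ell$, on the other hand, is the degree of the cycle.

The classical counterexamples to the integral Hodge conjecture are the
torsion classes of \cite{AH} and Koll\'ar's curve classes on
hypersurfaces \cite{Kol}; see \cite{To} for number fields and
\cite{EGS}, \cite{ES} for abelian varieties. Reduction at a prime was used
to obstruct algebraicity in \cite{BE}, and to study congruence covers in
\cite{FKW}. The extensions of Tate twists which underlie our argument are
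close to those studied by Feng, Galatius and Venkatesh \cite{FGV}, and
$K$-groups were found in the homology of congruence subgroups by Calegari
\cite{Ca}. The idea of 2.8 and 2.9, to relate odd classes of an $\ell$-adic
local system to Hodge bundles through Chern classes of pro-\'etale vector
bundles, is due to Pan and Petrov \cite{PP}. We prove the case we need.

Section 2 proves the divisibility for any family of abelian varieties
with a suitable uniformization, and Section 3 applies it to Shimura
varieties. A lemma on the cohomology of congruence subgroups is left to
the appendix.

\vspace{1ex}
{\it Notation and conventions.}\
For a scheme $X$ over a number field, $\ovl{X}$ is its base change to
$\ovl{\Q}\subset\C$. Cohomology is \'etale for schemes and continuous for
profinite groups. We put $s_j(V)=j!\,\mathrm{ch}_j(V)$, which is an
integral polynomial in the Chern classes. For $B$ smooth and projective of
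pure dimension $m$ over a field $L$, the trace
$H^{j+2m}(B,\Lambda(i))\to H^j(L,\Lambda(i-m))$ is written $\int_B$. A
sign $\pm$ never depends on the variety.

\sect{2. The divisibility theorem}

\para{2.1}{Situation}
Let $X$ be a smooth projective geometrically connected variety over a
number field $E$. Let $A\to X$ be an abelian scheme of relative dimension
$g$, and $R$ a subring of $\mathrm{End}(A)$. Fix a prime $p$ and an
embedding $\ovl{\Q}\hookrightarrow\C_p$, and let $X^{\an}$ be the Berkovich
space of $X_{\C_p}$. We assume the following.

\vspace{1ex}
(U1)\ There is a Galois {\it topological} covering of $X^{\an}$, with
group $\Gamma$, over which $A[N]$ is constant for all $N$ prime to $p$.
It gives homomorphisms $\rho_N\colon\Gamma\to\Aut_R(A[N]_x)$, where $x$ is
a base point.

\vspace{1ex}
(U2)\ There is an integer $e\geq1$ which kills the image of
$$
\rho_N^{\ast}\colon H^j(\Aut_R(A[N]_x),\Q/\Z)\longrightarrow
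H^j(\Gamma,\Q/\Z)
$$
for all $j>0$ and all prime powers $N$ prime to $p$.

\para{2.2}{Pieces and degrees}
A {\it piece} consists of a prime $\ell\neq p$, an embedding
$\ovl{\Q}\hookrightarrow\ovl{\Q}_\ell$, and an idempotent
$\varepsilon\in R\otimes\Z_\ell$. Let $F$ be the closure of $E$ in
$\ovl{\Q}_\ell$. The $\ell$-divisible group
$\cA=\varepsilon A[\ell^\infty]$ has some height $n\leq2g$. On $X_F$ we have
the vector bundle $\Lie\cA=\varepsilon\,\Lie A$, whose dual we call
$\omega$. For a smooth connected projective $Z$ of dimension $m\geq1$ and
a morphism $f\colon Z\to\ovl{X}$, put
$$
\dg{Z}=\int_Zs_m(f^{\ast}\omega)\in\Z.
$$
If $m=1$ and $\varepsilon=1$, this is the degree of the Hodge line bundle.

\stat{2.3.\ Theorem}
{\sl There are positive integers $c$ and $c(\ell)$, depending only on
the situation 2.1 and, in the second case, on $\ell$, with the following
property. Suppose that $f^{\ast}\cA[\ell^k]$ is constant, where $k\geq1$.
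Then:

(a)\ $\ell^{m+1}-1$ divides $c\dg{Z}$.

(b)\ $\ell^{(2m+1)k}$ divides $c(\ell)\dg{Z}$.

(c)\ If $m=1$, then $\ell^{3k-2}$ divides $c\dg{Z}$.

\noindent
In particular, if $Z$ is a curve, then
$|\SL_2(\Z/\ell^k)|=\ell^{3k-2}(\ell^2-1)$ divides $c\dg{Z}$.}

\vspace{1ex}
The proof occupies the rest of this section. We may fix $m\leq\dim X$,
since $\dg{Z}=0$ for larger $m$.

\para{2.4}{Test varieties}
The algebraic classes in $H_{2m}(X(\C),\Z)$ form a finitely generated
group. Enlarging $E$ once and for all, we choose finitely many smooth
projective geometrically connected varieties $B_i\to X$ over $E$, of
dimension $m$, whose classes generate it. Write
$$
f_{\ast}[Z]=\sum a_i[B_i],\qquad\text{so that}\qquad
\dg{Z}=\sum a_i\dg{B_i}.
$$
We have no control over the field of definition of $Z$. The point of the
next proposition is that its conclusion nevertheless holds over $E$.

Let $N'$ be a power of $\ell$, put $Q=\GL_n(\Z/N')$, and let $Y\to X$ be
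the $Q$-torsor of bases of $\cA[N']$. It allows us to pull back cohomology
classes from $Q$ to $X$ and to the $B_i$.

\stat{2.5.\ Proposition}
{\sl Let $\gamma\in H^{2m+1}(Q,\Q/\Z)$ restrict to zero on a subgroup
$Q_0$, and suppose that $f$ lifts to $\ovl{Y}/Q_0$. Then}
$$
e\sum a_i\int_{B_i}\gamma=0\qquad\text{\sl in }H^1(E,\Q/\Z(-m)).
$$

\pf
Put $\Lambda=\Q/\Z$ and $X'=Y/Q_0$, with projection $\pi\colon X'\to X$.
We replace $\gamma$ by $e\gamma$, so that it vanishes on $\Gamma$ by (U2).
Let $P$ be the $Q$-module coinduced from the $Q_0$-module $\Lambda$; it
corresponds to the sheaf $\pi_{\ast}\Lambda$. Consider the sequence
$$
0\longrightarrow\Lambda\longrightarrow P\longrightarrow P/\Lambda
\longrightarrow0.
$$
As $\gamma$ vanishes on $Q_0$, it is the boundary of a class
$\eta\in H^{2m}(Q,P/\Lambda)$. As $\gamma$ vanishes on $\Gamma$, the
pull-back of $\eta$ to $\Gamma$ lifts to $H^{2m}(\Gamma,P)$. Let
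$$
t\in H^{2m}_{\text{\'et}}(X^{\an},\pi_{\ast}\Lambda)=
H^{2m}(\ovl{X'},\Lambda)
$$
be the image of such a lift. The equality is the comparison theorem for
proper varieties \cite{Be}, \cite{Hu}.

We claim that $t$ restricts to zero on every projective $Z'\to\ovl{X'}$ of
dimension $m$. By (U1) the $\Gamma$-torsor is locally trivial on the
topological space $|Z'^{\an}|$. So the map
$H^{2m}(\Gamma,P)\to H^{2m}_{\text{\'et}}(Z'^{\an},P)$ factors through the
cohomology of this compact space with local coefficients. The space has
dimension at most $m<2m$ \cite[\S1.2]{Be}, whence the claim. Applying it
to the Galois conjugates of $Z$, we get
$$
\int_Z\sigma t=0\qquad\text{for all }\sigma\in\Gal(\ovl{\Q}/E).
\leqno{\indent(2.5.1)}
$$

The class $t$ lifts the restriction of $\eta$ to $\ovl{X}$. This restriction
is Galois invariant, because $\eta$ lives on $X$ over $E$. Hence
$\sigma\mapsto\sigma t-t$ is a cocycle with values in
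$J=\pi^{\ast}H^{2m}(\ovl{X},\Lambda)$. On the other hand $\gamma$ vanishes
on $\ovl{X}$, so the Hochschild--Serre spectral sequence attaches to it a
class $\gamma^1\in H^1(E,H^{2m}(\ovl{X},\Lambda))$.

Up to sign, the image of $\gamma^1$ in $H^1(E,J)$ is the class of our
cocycle. To see this, compute the cohomology of $X$ by Galois cochains
with values in $R\Gamma(\ovl{X},-)$. Lift a cocycle for $\eta$ to a
$P$-valued cochain whose component of bidegree $(0,2m)$ is a cocycle
representing $t$. Its coboundary represents $\gamma$. It has no component
of bidegree $(0,2m+1)$, and its component of bidegree $(1,2m)$ is
$\sigma t-t$ up to a geometric coboundary.

Finally, $\int_Z\colon J\to\Lambda(-m)$ is Galois equivariant, since its
composite with $\pi^{\ast}$ is $\sum a_i\int_{\ovl{B}_i}$. It therefore
sends the image of $\gamma^1$ to $\pm\sum a_i\int_{B_i}\gamma$. By (2.5.1)
it sends our cocycle to zero.
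\qed

\para{2.6}{The tame class}
Put $M=\ell^{m+1}-1$, and let $\F$ be the field with $\ell^{m+1}$ elements.
Let $W$ be the ring of Witt vectors of $\ovl{\F}_\ell$, and $L$ its fraction
field. We identify $\F^{\times}=\mu_M(L)$ with $\Z/M$. Kummer theory and
the valuation then give an isomorphism $v\colon H^1(L,\Z/M)\to\Z/M$.

Let $\psi_1,\dots,\psi_n$ be the diagonal characters of the Borel subgroup
of $\GL_n\F$, and $\beta$ the Bockstein operator for
$\Z/M\to\Z/M^2\to\Z/M$. Corestrict the class
$\sum_i\psi_i\cup(\beta\psi_i)^m$ to $\GL_n\F$, and restrict the result to
$\GL_n\F_\ell$. This defines
$$
\gamma_{\mathrm{t}}\in H^{2m+1}(\GL_n\F_\ell,\Z/M).
$$

\stat{2.7.\ Proposition}
{\sl Suppose that $F\subset L$. Let $B$ be one of the test varieties, and
suppose that $A$ extends, with its $R$-action, to an abelian scheme over a
flat projective $W$-model $\cB$ of $B_L$. Then}
$$
(m+1)\,v\Bigl(\int_{B_L}\gamma_{\mathrm{t}}\Bigr)\equiv
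\pm(m+1)^2\,n!\,\dg{B}\pmod M.
$$

\pf
Let $B'\to B_L$ be the finite \'etale cover which classifies complete flags
of $\F$-subspaces in $\cG=\cA[\ell]\otimes\F$. Its degree $b$ satisfies
$b\equiv n!$ mod $M$, and
$$
\int_{B_L}\gamma_{\mathrm{t}}=\sum_i\int_{B'}\psi_i\cup(\beta\psi_i)^m.
$$
By flattening \cite[5.2.2]{RG}, there is a normal flat projective model
$\cB'\to\cB$ of $B'$ over which the closures of the steps of the flag are
flat. The graded quotients $\cG_1,\dots,\cG_n$ are then finite flat schemes
of $\F$-vector spaces of dimension one.

By Raynaud's classification \cite[1.2.2, 1.4.1]{Ra}, each $\cG_i$ is
given by line bundles $L_j$, for $j\in\Z/(m+1)$, and maps
$u_j\colon L_j^{\ell}\to L_{j+1}$. Its equations are
$x_j^\ell=u_jx_{j+1}$. We drop the index $i$ for a moment. The $u_j$ are
isomorphisms over $B'$, so their divisors $V_j$ are vertical. Composing
them gives maps $L_j^M\to\O$ with divisors
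$$
W_j=\sum_{a=0}^m\ell^{m-a}V_{j+a}.
$$
Over $B'$ this trivialization of $L_j^M$ defines the $\mu_M$-torsor
$\psi^{\pm\ell^j}$. We regard $L_j$ as the vertical $\Q$-divisor $-W_j/M$.
Then $V_j=L_{j+1}-\ell L_j$, and intersection numbers of $m+1$ such
divisors are defined. Put $r_j=L_j^m\cdot W_j=-M\cdot L_j^{m+1}$, which is
an integer.

We first show that
$$
r_j\equiv\pm v\Bigl(\int_{B'}\psi\cup(\beta\psi)^m\Bigr)\pmod M.
\leqno{\indent(2.7.1)}
$$
Replacing $\psi$ by $\psi^{\ell^j}$ multiplies the right-hand side by
$\ell^{j(m+1)}\equiv1$. So we may let $\psi$ be the torsor defined by $L_j$.
Then $\beta\psi=\pm c_1(L_j)$, by comparison with the Kummer sequence.
Represent $c_1(L_j)^m\cap[\cB']$ by the sum of a horizontal $1$-cycle $H$
and a vertical one $H'$. Up to sign, the integral is the product of the
norms of the Kummer classes of $\psi$ at the generic points of $H$, taken
with their multiplicities. Its valuation is $\pm H\cdot W_j$. Since
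$H'\cdot W_j=-M(H'\cdot L_j)\equiv0$, we get (2.7.1).

For a perfect complex on $\cB'$ which is acyclic over $B'$, let $\nu$ be
$(m+1)!$ times the degree of its localized Chern character in dimension
zero \cite[18.1, 20.1]{Fu}. This is additive in exact triangles. We
evaluate it on the co-Lie complex of $\cG$ in two ways.

As a group scheme $\cG$ is $\cA[\ell]^{m+1}$, so its co-Lie complex is the
sum of $m+1$ copies of $[\ell\colon\omega\to\omega]$. The divisor of $\ell$
is the special fibre, and is principal. Hence $\nu=(m+1)^2\,b\,\dg{B}$.

The equations show that the co-Lie complex of $\cG_i$ is
$\bigoplus_j[u_j\colon L_j^\ell\to L_{j+1}]$. Its contribution to $\nu$ is
$$
\sum_j\bigl(L_{j+1}^{m+1}-\ell^{m+1}L_j^{m+1}\bigr)
=-M\sum_jL_j^{m+1}=\sum_jr_j.
$$
Summing over $i$ and using (2.7.1), we obtain the assertion.
\qed

\para{2.8}{The wild class}
Vector bundles on a small v-stack over $\mathrm{Spd}\,\Q_\ell$
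(see \cite{Sc}) have Chern classes with coefficients in $\Z/\ell^a(i)$.
Indeed, the functor $S\mapsto S^{\diamond}$ on $\Q_\ell$-schemes of finite
type preserves fibre products and takes \'etale coverings to v-coverings.
So the universal classes on $B\GL_n$ can be pulled back. The usual formulas
for exact sequences and tensor products hold, because they hold
universally. For an algebraic bundle we get the usual classes. All
cohomology groups below with finite coefficients are finite, and we pass
to the limit over $a$.

Put $U=\GL_n\Z_\ell$ and $G=\Gal(\ovl{\Q}_\ell/\Q_\ell)$. The tautological
bundle $V$ on $[\mathrm{Spd}\,\Q_\ell/U]$ has a class
$$
s_{m+1}(V)\in H^{2m+2}(U\times G,\Z_\ell(m+1)).
$$
By local duality and the Euler characteristic formula,
$H^j(G,\Z_\ell(m+1))$ has rank one for $j=1$ and is finite otherwise. If
$m=1$ and $\ell\geq5$, it is $\Z_\ell$ for $j=1$ and zero otherwise. By the
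K\"unneth formula we can therefore write
$$
b_\ell\,s_{m+1}(V)=\gamma_{\mathrm{w}}\times\xi,\qquad
\gamma_{\mathrm{w}}\in H^{2m+1}(U,\Z_\ell),\quad
\xi\in H^1(G,\Z_\ell(m+1)).
$$
Here $b_\ell$ is a power of $\ell$, equal to $1$ if $m=1$ and $\ell\geq5$.
Let $\inv\colon H^2(F,\Z_\ell(1))\to\Z_\ell$ be the invariant map.

\stat{2.9.\ Proposition}
{\sl For each test variety $B$,}
$$
\inv\Bigl(\xi\cup\int_{B_F}\gamma_{\mathrm{w}}\Bigr)=
\pm b_\ell\,(m+1)\,[F:\Q_\ell]\,\dg{B}.
$$

\pf
The bases of the Tate module $T$ of $\cA$ define a map
$B_F^{\diamond}\to[\mathrm{Spd}\,\Q_\ell/U]$, under which $V$ becomes
$T\otimes\widehat{\O}$. The cohomology of $B_F^{\diamond}$ is that of $B_F$
\cite{Sc}, \cite{Hu}. The $\varepsilon$-part of the relative Hodge--Tate
filtration \cite[\S2.2]{CS} is an exact sequence
$$
0\longrightarrow\Lie\cA\otimes\widehat{\O}(1)\longrightarrow
T\otimes\widehat{\O}\longrightarrow\omega'\otimes\widehat{\O}
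\longrightarrow0,
$$
where $\omega'$ is an algebraic vector bundle. Put
$x=c_1(\widehat{\O}(1))\in H^2(F,\Z_\ell(1))$. We have $x^2=0$. Moreover
$s_{m+1}$ vanishes on algebraic bundles, as $\mathrm{CH}^{m+1}(B_F)=0$.
Hence
$$
s_{m+1}(T\otimes\widehat{\O})=(m+1)\,s_m(\Lie\cA)\,x=
\pm(m+1)\,s_m(\omega)\,x.
$$

It remains to see that $\inv(x)=\pm[F:\Q_\ell]$. The class $x$ is the Kummer
boundary of the cyclotomic character $\chi$, viewed as a cocycle with values
in $\C_\ell^{\times}$. Put $w=2(\ell-1)$ and $u=1+2\ell$. Then
$\chi^w=u^{\alpha}$ for a homomorphism
$\alpha\colon\Gal(\ovl{F}/F)\to\Z_\ell$. Lift this cocycle by
$\sigma\mapsto(u^{1/\ell^a})^{\alpha(\sigma)}$. Taking the coboundary gives
$wx=\pm(u)\cup\alpha$, where $(u)$ is the Kummer class of $u$. By local
class field theory its invariant is $\pm\alpha(\mathrm{rec}_F\,u)$. Now
$\chi(\mathrm{rec}_F\,u)=N_{F/\Q_\ell}(u)^{\pm1}=u^{\pm[F:\Q_\ell]}$, so that
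$\alpha(\mathrm{rec}_F\,u)=\pm w[F:\Q_\ell]$.
\qed

\vspace{1ex}
Let $U_k$ be the kernel of $U\to\GL_n(\Z/\ell^k)$. For
$\gamma\in H^j(U,\Z_\ell)$ and $y\in\Q_\ell$, we write $y\gamma$ for the
resulting class with coefficients in $\Q_\ell/\Z_\ell$.

\stat{2.10.\ Lemma}
{\sl Let $\gamma\in H^j(U,\Z_\ell)$.

(a)\ There is an integer $a$ such that $\ell^{a-jk}\gamma$ vanishes on $U_k$
for all $k\geq1$.

(b)\ If $j=3$ and $\ell\geq5$, one can take $a=2$.}

\vspace{1ex}
The proof is given in the appendix.

\para{2.11}{Proof of Theorem 2.3}
The hypotheses of Proposition 2.7 hold for all $B_i$ outside a finite set of
primes $\ell$. In (a), the exceptional primes are absorbed into $c$. For the
others, apply Proposition 2.5 to $Q=\GL_n\F_\ell$, $Q_0=1$ and
$\gamma_{\mathrm{t}}/M$, and restrict to $L$. The map
$H^1(L,\Z/M(-m))\to H^1(L,\Q/\Z(-m))$ is injective, because $L$ contains all
roots of unity of order prime to $\ell$. Proposition 2.7 now gives
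$e(m+1)^2n!\dg{Z}\equiv0$ mod $M$. This proves (a).

Next put $y=\ell^{a-(2m+1)k}$, where $a$ is given by Lemma 2.10 for
$\gamma_{\mathrm{w}}$. For $k'$ large, $y\gamma_{\mathrm{w}}$ is inflated from
a class on $Q=U/U_{k'}$ which vanishes on $Q_0=U_k/U_{k'}$. The map $f$ lifts
to $\ovl{Y}/Q_0$, which is the scheme of bases of $\cA[\ell^k]$. Apply
Proposition 2.5, restrict to $F$, and take the cup product with $\xi$. In
$H^2(F,\Q_\ell/\Z_\ell(1))=\Q_\ell/\Z_\ell$, Proposition 2.9 gives
$$
e\,b_\ell\,(m+1)\,[F:\Q_\ell]\,\ell^{a-(2m+1)k}\dg{Z}=0.
$$
Since $[F:\Q_\ell]\leq[E:\Q]$ and $n\leq2g$, this proves (b). If $m=1$ and
$\ell\geq5$, then $b_\ell=1$ and $a=2$, which proves (c). For $\ell=2,3$,
assertion (c) follows from (b) after enlarging $c$.
\qed

\sect{3. The Shimura varieties}

\para{3.1}{Situation}
Let $K$ be an imaginary quadratic field, $p$ a prime which splits in $K$, and
$d\geq1$. We take

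\vspace{1ex}
$\bullet$ a central division algebra $D$ over $K$ of degree $d+1$, with
invariants $\pm1/(d+1)$ at the two primes above $p$;

$\bullet$ a positive involution of $D$ of the second kind;

$\bullet$ a compatible alternating form on $D$ of signature $(d,1)$.

\vspace{1ex}\noindent
Such data exist for all $K$, $p$ and $d$ \cite[I.7]{HT}. Those of \cite{KO}
have $K=\Q(\sqrt{-15})$, $p=2$ and $d=2$. Let $\G$ be the group of
similitudes. Choose a level $C=C_pC^p$ with $C_p$ maximal, and with $C^p$
neat and small enough for the moduli problem to be representable.

Let $X$ be a geometric component of the Shimura variety of level $C$. It is
defined over a number field, and $X(\C)$ is a compact quotient of the
$d$-dimensional ball. It carries a universal abelian scheme $A$, with an
action of an order $R\supset\O_K$ of $D$. Degrees are taken with respect to
the ample line bundle $\lambda=\det(\Lie A)^{\vee}$. For $N$ prime to $p$, let
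$X(N)$ be a geometric component of the scheme of bases of $A[N]$.

\para{3.2}{Uniformization}
Let $\Omega$ be Drinfeld's symmetric space of dimension $d$ over $\Q_p$. We
use \cite[Theorem 6.50]{RZ} in the following form. There is an inner form
$\I$ of $\G$, compact modulo its centre at infinity, with
$\I(\A^p_{\mathrm{f}})=\G(\A^p_{\mathrm{f}})$ and
$\I^{\mathrm{der}}(\Q_p)=\SL_{d+1}\Q_p$. For a suitable embedding
$\ovl{\Q}\hookrightarrow\C_p$,
$$
X^{\an}\cong\Gamma\backslash\Omega_{\C_p}.
$$
Here $\Gamma$ consists of the elements of $\I(\Q)$ which lie in a given
conjugate of $C^p$, and whose determinant and multiplier are units at $p$. It
embeds in $\PGL_{d+1}\Q_p$ as a torsion-free cocompact lattice, which preserves
types in the Bruhat--Tits building $\Delta$. The uniformization is equivariant
for the Hecke operators away from $p$. So the prime-to-$p$ Tate module of $A$
is the local system attached to $\Gamma\to\G(\A^p_{\mathrm{f}})$.

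\stat{3.3.\ Proposition}
{\sl Conditions (U1) and (U2) hold for $(X,A,R)$.}

\vspace{1ex}
\pf
As $\Gamma$ acts freely on $\Delta$, the map $\Omega_{\C_p}\to X^{\an}$ is a
topological covering. This gives (U1).

For (U2), fix $j$ with $1\leq j\leq d$; the higher cohomology of $\Gamma$
vanishes. Choose a prime $s\neq p$ at which $\I^{\mathrm{der}}$ is isotropic.
Let $\Sigma\subset\I^{\mathrm{der}}(\Q)$ be the group of elements which preserve
the Tate module at all primes other than $p$ and $s$. By strong approximation,
$\Sigma$ is dense in $\SL_{d+1}\Q_p$. Each $\alpha\in\Sigma$ commensurates
$\Gamma$, and defines a Hecke operator $T_\alpha$ on the finitely generated group
$H_j(\Gamma,\Z)$. Let $H$ be the quotient of this group by the images of all
the operators $T_\alpha-\deg T_\alpha$.

If $N$ is prime to $ps$, then $\alpha$ acts on $A[N]_x$, and conjugation by it
is an inner automorphism of $\Aut_R(A[N]_x)$. Hence $\rho_{N\ast}$ factors
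through $H$. It is thus enough to show that $H$ is finite, and to use two
different primes $s$.

If $H$ is infinite, there is a non-zero class in $H^j(\Gamma,\R)$ on which every
$T_\alpha$ acts by its degree. Represent it by a $\Gamma$-invariant harmonic
cochain $h$ on $\Delta$. Then $T_\alpha h$ is harmonic, so it equals
$(\deg T_\alpha)h$. It is also a sum of $\deg T_\alpha$ translates of $h$, one of
which is $\alpha^{\ast}h$. These translates descend to a common finite cover of
$\Gamma\backslash\Delta$, and have the same $L^2$-norm there. Equality in the
triangle inequality forces $\alpha^{\ast}h=h$.

By density, $h$ is invariant under $\SL_{d+1}\Q_p$. The invariant cochains form
the cochain complex of a single chamber, which is contractible. So $h$ is the
coboundary of an invariant cochain. That cochain is also $\Gamma$-invariant,
since $\Gamma$ preserves types. The class is therefore zero, a contradiction.
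\qed

\stat{3.4.\ Theorem}
{\sl There are positive integers $c$ and $c(\ell)$, depending only on $X$ and,
in the second case, on $\ell$, with the following property. Let $N=\ell^k$ with
$\ell\neq p$ and $k\geq1$. Let $Z$ be a closed subvariety of $X(N)_{\C}$ of
dimension $m\geq1$. Then
$$
c\cdot\deg Z\equiv0\pmod{|\SL_2(\Z/N)|}.
$$
If $\ell$ splits in $K$, then moreover}
$$
c\cdot\deg Z\equiv0\pmod{\ell^{m+1}-1},\qquad
c(\ell)\cdot\deg Z\equiv0\pmod{N^{2m+1}}.
$$

\pf
Every complex cycle is algebraically equivalent to one defined over
$\ovl{\Q}$, and we may resolve singularities. The first assertion is Theorem 2.3
with $\varepsilon=1$, applied to the components of a $1$-cycle representing
$\lambda^{m-1}\cap[Z]$.

Over $\ovl{\Q}$ the Hodge bundle is $\omega_1\oplus\omega_2$, according to the
action of $K$, with ranks $d+1$ and $d(d+1)$. The action of $D$ shows that
$\omega_1\cong L^{\oplus(d+1)}$ for a line bundle $L$. One eigenbundle of de Rham
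cohomology is an extension of $\omega_2^{\vee}$ by $\omega_1$, and it is flat.
Hence $\lambda$ is numerically equivalent to $2(d+1)L$, and
$$
\deg Z=2^m(d+1)^{m-1}\int_Zs_m(\omega_1).
$$
If $\ell$ splits in $K$, one of the idempotents of $\O_K\otimes\Z_\ell$ gives a
piece with $\omega=\omega_1$. We conclude by Theorem 2.3 (a) and (b).
\qed

\vspace{1ex}
Homology classes are subject to no such restriction.

\stat{3.5.\ Lemma}
{\sl There is an integer $c_1\geq1$ with the following property. For every
$N=\ell^k$ prime to $p$ and every $m$ with $1\leq m\leq d/2$, the group
$H_{2m}(X(N)(\C),\Z)$ contains a class whose degree divides $c_1$.}

\vspace{1ex}
\pf
Let $s$ be an odd prime, inert in $K$, at which all the data are unramified.
At a place above $s$, the variety $X$ has a smooth proper model over which $A$
extends \cite[\S5]{Kot}. The supersingular locus of the Shimura variety is
non-empty \cite{ViW}. It meets the special fibre $X_s$ of our component, since
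the Hecke operators away from $s$ permute the components transitively
\cite[2.2.5]{Ki}.

By Vollaard and Wedhorn \cite{VoW}, this locus is uniformized by a
Rapoport--Zink space whose irreducible components are projective of dimension
$\lfloor d/2\rfloor$. Over such a component, $A$ is isogenous to a constant
abelian scheme by an isogeny of $s$-power degree. We thus obtain a projective
variety $Z_s$ of dimension $m$, finite over $X_s$, on which $A[N]$ is constant for
all $N$ prime to $s$. It has positive degree, and it lifts to the special fibre
of $X(N)$ for all these $N$.

Let $a$ be the positive generator of the group of degrees of classes in
$H_{2m}(X(N)(\C),\Z)$. Then $\lambda^m$ is divisible by $a$ in integral cohomology
modulo torsion. Suppose $s\neq\ell$, and let $r\neq s$ be a prime. By smooth and
proper base change, the same divisibility holds in the $r$-adic cohomology of the
special fibre. Hence the $r$-part of $a$ divides $\deg Z_s$.

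Now fix three such primes $s$. For any $\ell$ and $r$, one of the three differs from
both. So $a$ divides the product of the three degrees. Taking the product over $m$
gives $c_1$.
\qed

\stat{3.6.\ Corollary}
{\sl Let $d\geq3$ and $1\leq m<d/2$. Let $X'$ be a cover of $X$ lying below $X(N)$,
and $h$ the degree of $X(N)\to X'$. Every class in $H_{2m}(X'(\C),\Z)$ is a Hodge
class. The quotient of this group by the algebraic classes has a cyclic quotient
whose order $\delta$ satisfies
$$
cc_1h\,\delta\equiv0\pmod{|\SL_2(\Z/N)|}.
$$
If $\ell$ splits in $K$, then moreover $\ell^{m+1}-1$ divides $cc_1h\,\delta$, and
$N^{2m+1}$ divides $c(\ell)c_1h\,\delta$.

In particular, the integral Hodge conjecture fails on $X(N)$ for all but finitely
many prime powers $N$ prime to $p$, with $\delta\geq3N^3/(4cc_1)$.}

\vspace{1ex}
\pf
The variety $X'$ is again the quotient of $\Omega$ by a torsion-free cocompact
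lattice. Hence $b_{2m}(X')=1$, by Schneider and Stuhler \cite[\S5]{SS}, and all
classes are Hodge classes. The degree maps $H_{2m}(X'(\C),\Z)$ onto $a\Z$, where $a$
divides $c_1$ by Lemma 3.5. It maps the algebraic classes onto a subgroup
$a\delta\Z$. Pulling a cycle back to $X(N)$ multiplies its degree by $h$, so Theorem
3.4 applies to the number $ha\delta$.
\qed

\stat{3.7.\ Remark}
(3.7.1)\ Let $\ell$ be a prime of good reduction which splits in $K$, and let $X'$
have Iwahori level at $\ell$. Then $h$ divides a product of powers of $\ell$ and
$\ell-1$. So the odd part of $\ell+1$ divides $cc_1\delta$. By Dirichlet's theorem,
any odd integer prime to the discriminant of $K$ divides $\delta$ for infinitely
many $\ell$.

\vspace{1ex}
(3.7.2)\ The modulus $|\SL_2(\Z/N)|$ in Theorem 2.3 cannot be enlarged. For $d=1$
this is shown by the curve $X(N)$ itself. For general $d$, let $F_0$ be a totally real
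field of degree $d$ in which $p$ splits completely. Take for $D$ a quaternion algebra
over $KF_0$ ramified at all primes above $p$, with signature $(1,1)$ everywhere. Then
\cite[Theorem 6.50]{RZ} presents $X$ as an irreducible quotient of a product of $d$
Drinfeld half planes. The proof of Proposition 3.3 applies without change.

Let $\varepsilon$ belong to a prime of $KF_0$ of degree one, unramified in $D$. The
degree of the connected cover trivializing $\cA[N]$ divides $|\SL_2(\Z/N)|$. So, up to
the factor $c$, the degree of every curve on this cover is divisible by the degree of
the cover itself. The inverse image of a fixed curve shows that no more is true.

\vspace{1ex}
(3.7.3)\ We do not know whether Theorem 3.4 is optimal for ball quotients of dimension
$d\geq3$, nor whether it holds for Shimura varieties without a $p$-adic uniformization.
For the surfaces of \cite{KO} it gives no counterexample, as the integral Hodge conjecture
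holds for divisors.

\sect{4. Appendix: Proof of Lemma 2.10}

\stat{4.1}
A class $y\gamma$ vanishes on $U_k$ as soon as the corresponding class in
$H^j(U_k,\Q_\ell)$ is represented by a cocycle with values in $\Z_\ell$. So we may work
with rational cohomology.

By Lazard \cite[V.2.3.10]{La}, $\gamma$ is rationally represented by a locally analytic
inhomogeneous cocycle, which we may take to be normalized. Near the identity it is a
convergent power series in the entries of $g_1-1,\dots,g_j-1$. It vanishes when any $g_i$
equals $1$, so each of its monomials has degree at least $j$. Hence, for some $a$ and all
large $k$, its values on $U_k^j$ lie in $\ell^{jk-a}\Z_\ell$. Enlarging $a$ takes care of
the remaining $k$. This proves (a).

\stat{4.2}
Now let $j=3$ and $\ell\geq5$. By \cite[V.2.4.10]{La},
$H^3(U_1,\Q_\ell)=H^3(\mathfrak{gl}_n,\Q_\ell)$. This is zero for $n\leq1$ and has
dimension one for $n\geq2$; we assume the latter. We use Hamida's cocycle \cite{Ha}. For
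$g_0,\dots,g_3\in U_1$, put $\nu=\sum x_ig_i$ on the standard $3$-simplex, and
$$
\phi(g_0,g_1,g_2,g_3)=\int\mathrm{tr}\bigl((\nu^{-1}d\nu)^3\bigr).
$$
The integral is taken term by term, after expanding $\nu^{-1}$ in powers of $\nu-1$.

Suppose that all $g_i$ lie in $U_k$. The term of degree $r\geq3$ in $\nu-1$ is $\ell^{kr}$
times a polynomial of degree $r-3$ over $\Z_\ell$, times $dx_1dx_2dx_3$. Its integral lies
in $(\ell^{kr}/r!)\Z_\ell$. So the series converges. It is left invariant, and it is a
cocycle by Stokes' formula. Since $\ell\geq5$, the valuation $kr-v_\ell(r!)$ is $3k$ for
$r=3$ and is larger for $r>3$. Hence
$$
\phi(U_k^4)\subset\ell^{3k}\Z_\ell.
\leqno{\indent(4.2.1)}
$$
For $g_i=1+\ell y_i$ the leading term gives
$$
\ell^{-3}\phi(1,g_1,g_2,g_3)\equiv
{\textstyle\frac12}\,\mathrm{tr}\bigl(y_1[y_2,y_3]\bigr)\pmod\ell.
\leqno{\indent(4.2.2)}
$$

\stat{4.3}
Embed $\SL_2\Z_\ell$ in $U$. Let $S$ be a pro-$\ell$ Sylow subgroup of it, and put
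$S_1=S\cap U_1$, which has index $\ell$ in $S$. As $\ell\geq5$, both groups are
torsion-free. They are therefore orientable Poincar\'e groups of dimension $3$
\cite[V.2.5.8]{La}. So $H^3(S_1,\Z_\ell)\cong\Z_\ell$, and the restriction from $S$ has
image $\ell\Z_\ell$.

The ring $H^{\ast}(S_1,\F_\ell)$ is the exterior algebra on the three coordinates
$\chi_1,\chi_2,\chi_3$ of $\mathfrak{sl}_2(\F_\ell)$ in its standard basis
\cite[V.2.2.6]{La}. In these coordinates the right-hand side of (4.2.2) is the determinant
of $(y_1,y_2,y_3)$. It represents $6\chi_1\chi_2\chi_3\neq0$. Hence $\ell^{-3}\phi$ generates
$H^3(S_1,\Z_\ell)$.

In particular $\phi$ spans $H^3(U_1,\Q_\ell)$, and $\gamma$ restricts to $z\phi$ for some
$z\in\Q_\ell$. Since $\gamma$ is an integral class on $S$, restriction to $S_1$ gives
$\ell^3z\in\ell\Z_\ell$. By (4.2.1), the cocycle $\ell^{2-3k}z\phi$ is then integral on $U_k$.
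This proves (b).
\qed

\begin{small}
\begin{thebibliography}{CMSZ}
\bibitem[AH]{AH} M.~Atiyah, F.~Hirzebruch, Analytic cycles on complex manifolds, Topology 1 (1962).
\bibitem[Be]{Be} V.~Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, Publ.\ Math.\ IH\'ES 78 (1993).
\bibitem[BE]{BE} S.~Bloch, H.~Esnault, The coniveau filtration and non-divisibility for algebraic cycles, Math.\ Ann.\ 304 (1996).
\bibitem[Ca]{Ca} F.~Calegari, The stable homology of congruence subgroups, Geom.\ Topol.\ 19 (2015).
\bibitem[CS]{CS} A.~Caraiani, P.~Scholze, On the generic part of the cohomology of compact unitary Shimura varieties, Ann.\ of Math.\ 186 (2017).
\bibitem[CMSZ]{CMSZ} D.~Cartwright, A.~Mantero, T.~Steger, A.~Zappa, Groups acting simply transitively on the vertices of a building of type $\tilde A_2$, II, Geom.\ Dedicata 47 (1993).
\bibitem[EGS]{EGS} P.~Engel, O.~de Gaay Fortman, S.~Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, preprint (2025).
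\bibitem[ES]{ES} P.~Engel, S.~Schreieder, On the degree of subvarieties on abelian varieties, arXiv:2606.31894.
\bibitem[FKW]{FKW} B.~Farb, M.~Kisin, J.~Wolfson, The essential dimension of congruence covers, Compos.\ Math.\ 157 (2021).
\bibitem[FGV]{FGV} T.~Feng, S.~Galatius, A.~Venkatesh, The Galois action on symplectic $K$-theory, Invent.\ Math.\ 230 (2022).
\bibitem[Fu]{Fu} W.~Fulton, Intersection theory, 2nd ed., Springer, 1998.
\bibitem[Ha]{Ha} N.~Hamida, Le r\'egulateur $p$-adique, C.\ R.\ Math.\ Acad.\ Sci.\ Paris 342 (2006).
\bibitem[HT]{HT} M.~Harris, R.~Taylor, The geometry and cohomology of some simple Shimura varieties, Ann.\ of Math.\ Studies 151, 2001.
\bibitem[Hu]{Hu} R.~Huber, \'Etale cohomology of rigid analytic varieties and adic spaces, Vieweg, 1996.
\bibitem[Ka]{Ka} F.~Kato, On the Shimura variety having Mumford's fake projective plane as a connected component, Math.\ Z.\ 259 (2008).
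\bibitem[KO]{KO} F.~Kato, H.~Ochiai, Arithmetic structure of CMSZ fake projective planes, J.\ Algebra 305 (2006).
\bibitem[Ki]{Ki} M.~Kisin, Integral models for Shimura varieties of abelian type, J.\ Amer.\ Math.\ Soc.\ 23 (2010).
\bibitem[Kol]{Kol} J.~Koll\'ar, Trento examples, in: Classification of irregular varieties, Lecture Notes in Math.\ 1515, 1992.
\bibitem[Kot]{Kot} R.~Kottwitz, Points on some Shimura varieties over finite fields, J.\ Amer.\ Math.\ Soc.\ 5 (1992).
\bibitem[La]{La} M.~Lazard, Groupes analytiques $p$-adiques, Publ.\ Math.\ IH\'ES 26 (1965).
\bibitem[Mu]{Mu} D.~Mumford, An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$, Amer.\ J.\ Math.\ 101 (1979).
\bibitem[PP]{PP} L.~Pan, A.~Petrov, work on characteristic classes of $p$-adic local systems, announced in lectures.
\bibitem[PY]{PY} G.~Prasad, S.-K.~Yeung, Arithmetic fake projective spaces and arithmetic fake Grassmannians, Amer.\ J.\ Math.\ 131 (2009).
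\bibitem[RZ]{RZ} M.~Rapoport, Th.~Zink, Period spaces for $p$-divisible groups, Ann.\ of Math.\ Studies 141, 1996.
\bibitem[Ra]{Ra} M.~Raynaud, Sch\'emas en groupes de type $(p,\dots,p)$, Bull.\ Soc.\ Math.\ France 102 (1974).
\bibitem[RG]{RG} M.~Raynaud, L.~Gruson, Crit\`eres de platitude et de projectivit\'e, Invent.\ Math.\ 13 (1971).
\bibitem[SS]{SS} P.~Schneider, U.~Stuhler, The cohomology of $p$-adic symmetric spaces, Invent.\ Math.\ 105 (1991).
\bibitem[Sc]{Sc} P.~Scholze, \'Etale cohomology of diamonds, arXiv:1709.07343.
\bibitem[To]{To} B.~Totaro, On the integral Hodge and Tate conjectures over a number field, Forum Math.\ Sigma 1 (2013).
\bibitem[Va]{Va} Y.~Varshavsky, $p$-adic uniformization of unitary Shimura varieties, Publ.\ Math.\ IH\'ES 87 (1998).
\bibitem[ViW]{ViW} E.~Viehmann, T.~Wedhorn, Ekedahl--Oort and Newton strata for Shimura varieties of PEL type, Math.\ Ann.\ 356 (2013).
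\bibitem[VoW]{VoW} I.~Vollaard, T.~Wedhorn, The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$ II, Invent.\ Math.\ 184 (2011).
\end{thebibliography}
\end{small}
\end{document}
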